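\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\zb}{\bar z}
\newcommand{\la}{\lambda}
\newcommand{\lb}{\bar\lambda}
\DeclareMathOperator{\tr}{tr}

\title{Energy properties of the $H$-system and the sharp constant in its Dirichlet problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dirichlet problem for $\Delta u=2Hu_x\wedge u_y$ on the disc is solvable whenever the Dirichlet energy of the boundary datum is at most $\pi/H^2$. The constant $\pi$ is optimal and replaces the constant $2\pi/3$ obtained by Steffen in 1976. The solution is a global minimizer of a Kirchhoff-type energy, whose weak lower semicontinuity we characterize. A new sharp energy inequality for the $H$-system shows that the Kirchhoff term is inactive at the minimizer. We also find the optimal energy range for uniqueness.
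\end{abstract}

\section{Introduction}

A soap film separating two regions of different pressure is described, in conformal coordinates, by the $H$-system
\begin{equation}\label{Hsys}
\Delta u=2H\,u_x\wedge u_y,\qquad z=x+iy\in B,
\end{equation}
whose existence theory goes back to Heinz \cite{He1}. Here $B\subset\C$ is the open unit disc, $u:B\to\R^3$ parametrizes the film, and the constant $H\neq0$ is its mean curvature.

Let $D(u)=\frac12\int_B|\nabla u|^2$ be the Dirichlet energy. The purpose of this paper is to determine the largest value of $H^2D(u_0)$ which guarantees the solvability of
\[
\left\{\begin{array}{lll}
\Delta u=2H\,u_x\wedge u_y&\mbox{in}&B,\\
u=u_0&\mbox{on}&\partial B.
\end{array}\right.\eqno{(\mathscr P_H)}
\]
Some restriction is needed: by an argument of Heinz \cite{He2}, there is no solution for $u_0=(Rx,Ry,0)$ if $|H|R>1$. For this datum $\|u_0\|_\infty=R$ and $D(u_0)=\pi R^2$. In terms of the supremum norm the picture is complete, since Hildebrandt \cite{Hi} proved existence for $|H|\,\|u_0\|_\infty\le1$. In terms of the energy, Wente \cite{We} proved existence for small $H^2D(u_0)$, and Steffen \cite{St1,St2} reached the condition
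\begin{equation}\label{Steffen}
H^2D(u_0)\le\frac{2\pi}3 .
\end{equation}
Heinz's example makes $\pi$ the expected threshold. To our knowledge this has remained open, and no universal constant larger than $2\pi/3$ has been obtained; see Struwe \cite{S2,S3} for accounts of the theory. Later work carried Steffen's method to manifolds (Duzaar and Steffen \cite{DS}) and to the heat flow (B\"ogelein, Duzaar and Scheven \cite{BDS}). Second solutions were found by Brezis and Coron \cite{BC} and Struwe \cite{S1}. Uniqueness is known for sufficiently small energy, see Wente \cite{We} and, for variable $H$, Cheng, Lin and Zhou \cite{CLZ}. The recent rigidity theorems of Espinar \cite{Es}, Guo, Huang, Huang, Lin and Wei \cite{GHHLW}, and Maximo and Nunes \cite{MN} concern circular boundary data.

The energy of $(\mathscr P_H)$ contains a critical cubic term, and it is neither bounded below nor weakly lower semicontinuous. We restore both properties by an idea of Faraci, Farkas and Krist\'aly \cite{FFK}. They observed that a Kirchhoff term, quartic in the norm, can dominate a critical nonlinearity: one splits off the weak limit and applies the sharp critical inequality to the remainder, which reduces lower semicontinuity to a scalar inequality. We use such a term as a penalization, and then prove that the minimizer lies in the region where the penalization vanishes.

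We now fix the notation. Let $W=W^{1,2}(B;\R^3)$, $W_0=W_0^{1,2}(B;\R^3)$ and $\|u\|^2=2D(u)$. For $\varphi\in C_c^\infty(B;\R^3)$ and $u,v\in W$, put
\[
T(\varphi,u,v)=\frac12\int_B\varphi\cdot(u_x\wedge v_y+v_x\wedge u_y).
\]
The following facts are classical, see Wente \cite{We} and Brezis and Coron \cite[Appendix]{BC}. One has
\begin{equation}\label{Wente}
|T(\varphi,u,v)|\le C\|\varphi\|\,\|u\|\,\|v\|,
\end{equation}
so $T$ extends continuously to $W_0\times W\times W$. It is symmetric in the last two arguments, and also in the first two when these belong to $W_0$. The isoperimetric inequality
\begin{equation}\label{iso}
|T(w,w,w)|\le\frac{D(w)^{3/2}}{2\sqrt\pi},\qquad w\in W_0,
\end{equation}
holds, and its constant is optimal. A \emph{weak solution} of $(\mathscr P_H)$ is a map $u\in u_0+W_0$ such that
\begin{equation}\label{weak}
\int_B\nabla u\cdot\nabla\varphi+2HT(\varphi,u,u)=0\qquad\mbox{for all }\varphi\in W_0.
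\end{equation}
Weak solutions are smooth in $B$, and on $\overline B$ if $u_0$ is smooth; see \cite{We,BC,S2}.

Let $h$ be the harmonic map in $u_0+W_0$. Then $D(h+w)=D(h)+D(w)$ for $w\in W_0$, and in particular $D(h)\le D(u_0)$. For a convex $C^1$ function $M:[0,\infty)\to\R$, the Kirchhoff-type energy $\E_M:W_0\to\R$ is
\[
\E_M(w)=M\big(D(h+w)\big)+2HV(w),\qquad V(w)=T(w,h,h)+T(w,w,h)+\tfrac13T(w,w,w).
\]
The choice $M(s)=s$ gives the usual energy of $(\mathscr P_H)$. Its second variation at $u=h+w$ is
\[
Q_u(\varphi)=\|\varphi\|^2+4HT(\varphi,\varphi,u),\qquad\varphi\in W_0.
\]

Our first theorem collects the energy properties that we need.

\begin{theorem}\label{main}
Let $H\neq0$ and $u_0\in W$, and let $h$ and $M$ be as above.
\begin{itemize}
\item[(i)] $\E_M$ is sequentially weakly lower semicontinuous on $W_0$ if and only if
\begin{equation}\label{scalar}
M\big(D(h)+t\big)-M\big(D(h)\big)\ge\frac{|H|}{3\sqrt\pi}\,t^{3/2}\qquad\mbox{for all }t\ge0.
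\end{equation}
\item[(ii)] Every weak solution $u$ of $(\mathscr P_H)$ satisfies
\begin{equation}\label{key}
D(h)\ge D(u)-\frac{H^2}{4\pi}D(u)^2.
\end{equation}
\item[(iii)] If $u$ is a weak solution with $H^2D(u)\le2\pi$, then $Q_u\ge0$. If $H^2D(u)<2\pi$, then $Q_u(\varphi)>0$ for all $\varphi\neq0$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem1}
(i) The main novelty is \eqref{key}, which requires no conformality, stability or smallness. Equality holds for all spherical caps
\begin{equation}\label{caps}
u^\ell=\frac{(2\ell x,\,2\ell y,\,\ell^2|z|^2-1)}{H(1+\ell^2|z|^2)},\qquad\ell>0,
\end{equation}
for which $H^2D(u^\ell)=4\pi\ell^2/(1+\ell^2)$ and $H^2D(h)=4\pi\ell^2/(1+\ell^2)^2$. The inequality has the form of Bol's isoperimetric inequality, which L\'opez and Montiel \cite{LM} applied to constant mean curvature discs. Here the energy of the harmonic extension replaces the squared boundary length divided by $4\pi$.

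(ii) One can write \eqref{key} as the Wente-type estimate $D(w)\le\frac{H^2}{4\pi}D(u)^2$, where $w\in W_0$ solves $\Delta w=2Hu_x\wedge u_y$. This estimate is false for general maps $u$. For the horizontal projection of the hemisphere $u^1$, the extremal of Ge \cite{Ge}, one has $D(w)=\frac{3H^2}{8\pi}D(u)^2$. Our proof therefore uses the integrable structure of \eqref{Hsys}.
\end{remark}

We give two applications of Theorem \ref{main}. When $H^2D(h)\le\pi$, we write
\[
D_\pm=\frac{2\pi}{H^2}\left(1\pm\sqrt{1-\frac{H^2D(h)}{\pi}}\right).
\]
The first application determines the optimal constant in \eqref{Steffen}.

\begin{theorem}\label{exist}
Let $H\ne0$.
\begin{itemize}
\item[(i)] If $u_0\in W$ and $H^2D(u_0)\le\pi$, then $(\mathscr P_H)$ has exactly one weak solution $\underline u$ with $H^2D(\underline u)\le2\pi$. It satisfies $D(\underline u)\le D_-$.
\item[(ii)] For every $c>\pi$ there is a smooth $u_0$ with $H^2D(u_0)=c$ for which $(\mathscr P_H)$ has no weak solution.
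\end{itemize}
\end{theorem}

The second application locates the remaining solutions and extends the multiplicity results of \cite{BC,S1} to the whole range of energies below the threshold.

\begin{theorem}\label{second}
Under the assumptions of Theorem {\rm\ref{exist}/(i)}, every weak solution $u\neq\underline u$ satisfies $D(u)\ge D_+$. If $h$ is bounded and $0<H^2D(h)<\pi$, then such a solution exists.
\end{theorem}

The caps $u^\ell$ and $u^{1/\ell}$ have the same boundary values up to a translation. Hence both bounds $D_\pm$ are attained, and letting $\ell\to1$ shows that the number $2\pi$ in the uniqueness statement cannot be increased.

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem {\rm\ref{main}/(i)}]
We follow the scheme of \cite{FFK}. The splitting of the volume term is familiar from \cite{We,BC}.

\emph{Step 1.} Assume \eqref{scalar}. Let $w_n\rightharpoonup w$ in $W_0$, and put $u=h+w$ and $v_n=w_n-w$. We pass to a subsequence which realizes $\liminf\E_M(w_n)$ and along which $D(v_n)\to t$. Then $D(h+w_n)\to D(u)+t$. By the symmetries of $T$,
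\begin{equation}\label{expand}
V(w+v_n)=V(w)+T(v_n,u,u)+T(v_n,v_n,u)+\tfrac13T(v_n,v_n,v_n).
\end{equation}
We have $T(v_n,u,u)\to0$ by weak convergence. If $u$ is smooth on $\overline B$, then
\[
|T(v_n,v_n,u)|\le C_u\|v_n\|_{L^2}\|v_n\|\to0
\]
by Rellich's theorem. By \eqref{Wente} and density, $T(v_n,v_n,u)\to0$ for every $u\in W$. Thus \eqref{iso} gives
\[
\liminf_{n\to\infty}\E_M(w_n)-\E_M(w)\ge M\big(D(u)+t\big)-M\big(D(u)\big)-\frac{|H|}{3\sqrt\pi}t^{3/2}.
\]
Since $M$ is convex and $D(u)\ge D(h)$, the right-hand side is non-negative.

\emph{Step 2.} Suppose that \eqref{scalar} fails for some $t>0$. Since \eqref{iso} is optimal and $T(v,v,v)$ is odd in $v$, there is $v\in C_c^\infty(B;\R^3)$ with $D(v)=t$ and
\[
\delta:=M\big(D(h)+t\big)-M\big(D(h)\big)+\tfrac{2H}3T(v,v,v)<0.
\]
Extend $v$ by zero and put $v_n(z)=v(nz)$. Then $v_n\rightharpoonup0$, $D(v_n)=t$ and $T(v_n,v_n,v_n)=T(v,v,v)$. As in Step 1, $\E_M(v_n)\to\E_M(0)+\delta<\E_M(0)$.
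\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}/(ii)}]
We associate with $u$ a function on an auxiliary disc $\{|\la|\le1\}$. Its Cauchy data are determined by $D(u)$, its Laplacian at $\la=1$ involves $D(h)$, and its bilaplacian is non-negative.

For complex matrices we write $\langle X,Y\rangle=\tr(XY^*)$ and $|X|^2=\langle X,X\rangle$. Since $\langle XX^*,X^*X\rangle\ge0$,
\begin{equation}\label{comm}
|[X,X^*]|^2\le|XX^*|^2+|X^*X|^2\le2|X|^4.
\end{equation}

\emph{Step 1: a linear estimate.} Let $f$ be a matrix function, smooth on $\overline B$ and holomorphic in $B$. Let $\rho$ be the Hermitian matrix function with $\rho_{z\zb}=[f,f^*]$ in $B$ and $\rho=0$ on $\partial B$. We claim that
\begin{equation}\label{SV}
\frac1\pi\int_B|\rho_{\zb}|^2\le\left(\frac1\pi\int_B|f|^2\right)^2.
\end{equation}
This is a version of Saint-Venant's inequality, and we adapt Davenport's power series proof, see P\'olya and Szeg\H{o} \cite{PSz}.

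Let $-\omega_{z\zb}=|f|^2$ in $B$ and $\omega=0$ on $\partial B$. By \eqref{comm} and the positivity of the Green function, $|\rho|\le\sqrt2\,\omega$. Hence
\begin{equation}\label{SV1}
\int_B|\rho_{\zb}|^2=-\int_B\tr(\rho\,\rho_{z\zb})\le2\int_B\omega|f|^2.
\end{equation}
Write $f=\sum_{n\ge1}nc_nz^{n-1}$, where the $c_n$ decay rapidly. Then $\frac1\pi\int_B|f|^2=\sum n|c_n|^2$ and
\[
\omega(re^{i\theta})=\sum_{m,n\ge1}\langle c_m,c_n\rangle\big(r^{|m-n|}-r^{m+n}\big)e^{i(m-n)\theta}.
\]
Integration in polar coordinates yields
\[
\frac1\pi\int_B\omega|f|^2=\sum_{N\ge2}\sum_{m,n=1}^{N-1}\Gamma_N(m,n)\langle c_m,c_n\rangle\langle c_{N-m},c_{N-n}\rangle,
\]
where
\[
\Gamma_N(m,n)=2(N-m)(N-n)\left(\frac1{2N-m-n+|m-n|}-\frac1{2N}\right)=\frac{\min\{m,n\}\,(N-\max\{m,n\})}N.
\]
The kernel $\Gamma_N$ is symmetric and non-negative, and $\sum_n\Gamma_N(m,n)=m(N-m)/2$. The product of the two inner products has modulus at most $\frac12(|c_m|^2|c_{N-m}|^2+|c_n|^2|c_{N-n}|^2)$. Therefore
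\[
\frac1\pi\int_B\omega|f|^2\le\frac12\sum_{N\ge2}\sum_{m=1}^{N-1}m(N-m)|c_m|^2|c_{N-m}|^2=\frac12\Big(\sum_{n\ge1}n|c_n|^2\Big)^2.
\]
Together with \eqref{SV1}, this proves \eqref{SV}.

\emph{Step 2: flat connections.} For $r<1$, the map $u(r\,\cdot)$ solves \eqref{Hsys} and is smooth near $\overline B$. As $r\to1$, it converges to $u$ in $W$, and the harmonic extension of its trace converges to $h$. We may thus assume that $u$ is smooth near $\overline B$.

For $X\in\C^3$ let $\widehat X=\sum_jX_j\sigma_j$, where the $\sigma_j$ are the Pauli matrices. Then $[\widehat X,\widehat Y]=2i\widehat{X\wedge Y}$ and $|\widehat X|^2=2|X|^2$. Put
\[
U=\frac H2\,\widehat u,\qquad A=U_{\zb},\qquad S=\frac1\pi\int_B|A|^2.
\]
The matrix $U$ is Hermitian, so $A^*=U_z$. Since $u_z\wedge u_{\zb}=\frac i2u_x\wedge u_y$, equation \eqref{Hsys} becomes
\begin{equation}\label{matrix}
U_{z\zb}=A_z=(A^*)_{\zb}=[A,A^*].
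\end{equation}
Moreover,
\begin{equation}\label{Sdef}
|A|^2=\frac{H^2}8|\nabla u|^2,\qquad S=\frac{H^2D(u)}{4\pi}.
\end{equation}
From \eqref{matrix} we obtain, for every $\la\in\C$,
\begin{equation}\label{loop}
\big[\partial_z-(\lb-1)A^*,\ \partial_{\zb}+(\la-1)A\big]=(|\la|^2-1)[A,A^*].
\end{equation}
For $|\la|=1$ this is the loop of flat unitary connections of Pohlmeyer \cite{Po} and Uhlenbeck \cite{Uh}.

We continue this loop to all $\la\in\C$ by changing the metric. We use the following theorem of Donaldson \cite[Theorem 1]{Do}, in complex dimension one: \emph{on a holomorphic vector bundle over $\overline B$, every smooth Hermitian metric over $\partial B$ extends uniquely to a smooth Hermitian metric with flat Chern connection.}

Apply it to $\overline B\times\C^2$ with the holomorphic structure $\partial_{\zb}+(\la-1)A$ and the standard metric over $\partial B$. We obtain a metric $(\xi_1,\xi_2)\mapsto\xi_2^*k\,\xi_1$, where $k=k(z,\la)$ is positive definite and $k=I$ for $z\in\partial B$. By \eqref{loop} and uniqueness,
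\begin{equation}\label{kI}
k(\cdot,\la)\equiv I\qquad\mbox{if }|\la|=1.
\end{equation}

The function $k$ is smooth on $\overline B\times\C$. To see this, fix $\la_0$ and use a parallel orthonormal frame of the corresponding flat connection. In this frame, the flatness equation at $\la_0$ is $k(k^{-1}k_z)_{\zb}=0$, and its linearization at $k=I$ is $\frac14\Delta$ on Hermitian matrix functions with zero boundary values. This is an isomorphism from $C^{m+2,1/2}$ to $C^{m,1/2}$ for every $m$. The implicit function theorem gives solutions depending smoothly on $\la$ near $\la_0$. By Schauder regularity and uniqueness they coincide with $k(\cdot,\la)$.

\emph{Step 3: curvature identities.} Consider now the trivial bundle over $\overline B\times\C$. The operators
\[
\nabla_{\zb}=\partial_{\zb}+(\la-1)A,\qquad\nabla_{\lb}=\partial_{\lb}
\]
commute. The remaining components of the Chern connection of $k$ are
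\[
\nabla_z=\partial_z+\beta,\quad\beta=k^{-1}k_z-(\lb-1)k^{-1}A^*k,\qquad\quad\nabla_\la=\partial_\la+\eta,\quad\eta=k^{-1}k_\la.
\]
The same symbols denote the induced derivatives of endomorphisms, and $X^\dagger=k^{-1}X^*k$ is the adjoint with respect to $k$. The Chern curvature has type $(1,1)$, and the connection is flat for each fixed $\la$. Hence
\begin{equation}\label{zero}
[\nabla_{\zb},\nabla_{\lb}]=[\nabla_z,\nabla_\la]=[\nabla_z,\nabla_{\zb}]=0.
\end{equation}
The other curvature components are
\begin{equation}\label{psi}
\psi:=[\nabla_\la,\nabla_{\zb}]=A-\nabla_{\zb}\eta,\qquad
\psi^\dagger=[\nabla_z,\nabla_{\lb}]=-\beta_{\lb},\qquad
\rho:=[\nabla_\la,\nabla_{\lb}]=-\eta_{\lb}=\rho^\dagger.
\end{equation}
Since $k=I$ on $\partial B\times\C$, the endomorphisms $\eta$, $\rho$ and $\nabla_\la\rho$ vanish there. The Jacobi identity and \eqref{zero} give
\begin{equation}\label{Bianchi}
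\nabla_z\psi=0,\qquad\nabla_{\lb}\psi=\nabla_{\zb}\rho,\qquad
\nabla_z\nabla_{\zb}\rho=\nabla_z\nabla_{\lb}\psi=[\psi^\dagger,\psi].
\end{equation}

For fixed $\la$, put
\[
(X,Y)=\frac1\pi\int_B\tr(XY^\dagger),\qquad\|X\|_k^2=(X,X),\qquad g(\la)=\|\psi\|_k^2.
\]
Compatibility with the metric gives $\partial_\la(X,Y)=(\nabla_\la X,Y)+(X,\nabla_{\lb}Y)$, and similarly for $\partial_{\lb}$. Integrating by parts and using $\nabla_z\psi=0$, we find that
\begin{equation}\label{orth}
(\nabla_{\zb}X,\psi)=0\qquad\mbox{whenever }X=0\mbox{ on }\partial B.
\end{equation}

First, we compute $g(1)$. At $\la=1$ we have $k=I$, $\nabla_z=\partial_z$ and $\nabla_{\zb}=\partial_{\zb}$. Thus $\psi=(U-\eta)_{\zb}$ and $\psi_z=0$. So $U-\eta$ is harmonic and equals $U$ on $\partial B$, which means that $U-\eta=\frac H2\widehat h$. Consequently,
\begin{equation}\label{g1}
g(1)=\frac{H^2D(h)}{4\pi}.
\end{equation}

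Second, we differentiate $g$. By \eqref{Bianchi} and \eqref{orth},
\begin{equation}\label{gl}
g_\la=(\nabla_\la\psi,\psi)+(\psi,\nabla_{\zb}\rho)=(\nabla_\la\psi,\psi).
\end{equation}
Commuting derivatives by means of \eqref{psi}, we get
\[
\nabla_{\lb}\nabla_\la\psi=\nabla_\la\nabla_{\zb}\rho-[\rho,\psi]=\nabla_{\zb}\nabla_\la\rho-2[\rho,\psi].
\]
The term $\nabla_{\zb}\nabla_\la\rho$ is orthogonal to $\psi$ by \eqref{orth}, while
\[
([\rho,\psi],\psi)=\frac1\pi\int_B\tr\big(\rho[\psi,\psi^\dagger]\big)=-(\nabla_z\nabla_{\zb}\rho,\rho)=\|\nabla_{\zb}\rho\|_k^2.
\]
Hence $g_{\la\lb}=\|\nabla_\la\psi\|_k^2-2\|\nabla_{\zb}\rho\|_k^2$.

For fixed $\la$, choose a parallel orthonormal frame on $\overline B$. In this frame, \eqref{Bianchi} says that $f=\psi^*$ is holomorphic and that $\rho_{z\zb}=[f,f^*]$. By \eqref{SV}, $\|\nabla_{\zb}\rho\|_k^2\le g^2$. We conclude that
\begin{equation}\label{curv}
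g_{\la\lb}+2g^2\ge\|\nabla_\la\psi\|_k^2.
\end{equation}

\emph{Step 4: a potential for $g$.} Define
\[
\kappa(\la)=S-\frac1\pi\int_B\tr(A\beta).
\]
By \eqref{psi} and \eqref{orth},
\[
\kappa_{\lb}=(A,\psi)=(\psi+\nabla_{\zb}\eta,\psi)=g.
\]
Since $g$ is real, the real form $\kappa\,d\la+\bar\kappa\,d\lb$ is closed. So there is a smooth function $K:\C\to\R$ with $K_\la=\kappa$ and $K(1)=0$.

If $|\la|=1$, then $\beta=-(\lb-1)A^*$ by \eqref{kI}, and hence $\kappa(\la)=S\lb$. On the unit circle, the tangential derivative of $K$ is therefore $2\,\mathrm{Re}(i\la\kappa)=0$, and the outer normal derivative is $2\,\mathrm{Re}(\la\kappa)=2S$. It follows that
\[
G(\la)=e^{K(\la)}-1-S(|\la|^2-1)
\]
satisfies
\begin{equation}\label{clamped}
G=\partial_\nu G=0\qquad\mbox{on }\{|\la|=1\}.
\end{equation}

\emph{Step 5: conclusion.} We have $G_{\la\la}=e^K(\kappa^2+\kappa_\la)$. Differentiating twice in $\lb$ and using $\kappa_{\lb}=g$, we obtain
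\[
e^{-K}G_{\la\la\lb\lb}=|\kappa^2+\kappa_\la|^2+4|\kappa|^2g+4\,\mathrm{Re}(\bar\kappa g_\la)+2g^2+g_{\la\lb}.
\]
By \eqref{gl} and \eqref{curv},
\[
e^{-K}G_{\la\la\lb\lb}\ge|\kappa^2+\kappa_\la|^2+\|\nabla_\la\psi+2\kappa\psi\|_k^2\ge0.
\]
Thus $\Delta^2G\ge0$. By Boggio's theorem \cite{Bo}, the Green function of $\Delta^2$ on the disc with the boundary conditions \eqref{clamped} is positive. Hence $G\ge0$ for $|\la|\le1$. Since $G$ and its gradient vanish on the unit circle, $\Delta G=\partial_\nu^2G\ge0$ there. At $\la=1$ this reads
\[
0\le G_{\la\lb}(1)=g(1)+|\kappa(1)|^2-S=g(1)+S^2-S.
\]
In view of \eqref{Sdef} and \eqref{g1}, this is \eqref{key}.
\end{proof}

\begin{remark}
The objects in Steps 2--4 come from the geometry of loop groups. Up to a constant, $g\,|d\la|^2$ is induced by the K\"ahler metric of the based loop group, see Pressley and Segal \cite{PSe}, Freed \cite{Fr} and Donaldson \cite{Do}. The function $e^K$ plays the role of Quillen's determinant metric \cite{Qu}. These interpretations are not needed in the proof. The use of Boggio's theorem is modelled on the Bergman space argument of Duren, Khavinson, Shapiro and Sundberg \cite{DKSS}.
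\end{remark}

\begin{proof}[Proof of Theorem {\rm\ref{main}/(iii)}]
We adapt the method of Barbosa and do Carmo \cite{BdC} and Ruchert \cite{Ru} to solutions which need not be conformal. Let $\mu(\tau)$ be the first Dirichlet eigenvalue of a cap of area $\tau\in(0,4\pi)$ in the unit sphere. The function $\mu$ is continuous and strictly decreasing, and $\mu(2\pi)=2$. We use Bandle's Faber--Krahn inequality \cite{Ba,BdC}: \emph{a smooth conformal metric on a closed disc, with Gauss curvature at most $1$ and area at most $\tau$, has first Dirichlet eigenvalue at least $\mu(\tau)$.}

Let $A$ be as in \eqref{matrix}, and put $P=A^*$ and $q=|P|^2=\frac{H^2}8|\nabla u|^2$. Consider the unitary connection with components $\partial_z+P$ and $\partial_{\zb}-P^*$, now denoted by $\nabla_z$ and $\nabla_{\zb}$. By \eqref{matrix} and \eqref{loop} with $\la=0$, we have $\nabla_{\zb}P=0$ and $[\nabla_z,\nabla_{\zb}]=[P,P^*]$. Using \eqref{comm}, we obtain
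\[
q_z=\langle\nabla_zP,P\rangle,\qquad q_{z\zb}=|\nabla_zP|^2-|[P,P^*]|^2\ge|\nabla_zP|^2-2q^2.
\]
It follows that $(\log(q+\varepsilon))_{z\zb}\ge-2(q+\varepsilon)$ for $\varepsilon>0$. In other words, the metric $4(q+\varepsilon)|dz|^2$ has curvature at most $1$. Its area is $H^2D(u)+4\pi\varepsilon$.

Fix $\tau\in(0,2\pi]$ with $\tau\ge H^2D(u)$, and let $\varphi\in C_c^\infty(B;\R^3)$. We apply Bandle's inequality on a smaller disc containing the support of $\varphi$ and let $\varepsilon\to0$. This gives
\[
\int_B\big|\nabla|\varphi|\big|^2\ge\frac{\mu(\tau)}2\,H^2\int_B|\nabla u|^2|\varphi|^2.
\]
On the other hand, completing squares yields
\begin{align*}
Q_u(\varphi)&=\int_B|\varphi_x+Hu_y\wedge\varphi|^2+|\varphi_y-Hu_x\wedge\varphi|^2-H^2\big(|u_x\wedge\varphi|^2+|u_y\wedge\varphi|^2\big)\\
&\ge\int_B\big|\nabla|\varphi|\big|^2-H^2\int_B|\nabla u|^2|\varphi|^2,
\end{align*}
because $u_x\wedge\varphi$ and $u_y\wedge\varphi$ are orthogonal to $\varphi$. Therefore
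\[
Q_u(\varphi)\ge\Big(1-\frac2{\mu(\tau)}\Big)\int_B\big|\nabla|\varphi|\big|^2.
\]
By density this holds for all $\varphi\in W_0$. The factor is non-negative, and it is positive if $\tau<2\pi$. Both assertions follow.
\end{proof}

\section{Applications: proof of Theorems \ref{exist} and \ref{second}}

Replacing $u$ by $Hu$, we assume in both proofs that $H=1$.

\begin{proof}[Proof of Theorem {\rm\ref{exist}}]
(i) \emph{Existence.} We choose
\[
M(s)=\begin{cases}s,&0\le s\le2\pi,\\[1mm] \pi+\dfrac{s^2}{4\pi},&s\ge2\pi.\end{cases}
\]
This function is convex and of class $C^1$, with $M(0)=0$ and $M'(s)=\max\{1,s/(2\pi)\}$. Hence
\[
M\big(D(h)+t\big)-M\big(D(h)\big)\ge M(t)\ge\max\Big\{t,\frac{t^2}{4\pi}\Big\}\ge\frac{t^{3/2}}{2\sqrt\pi}\qquad\mbox{for all }t\ge0,
\]
where the last step compares the maximum with the geometric mean. By Theorem \ref{main}/(i), $\E_M$ is sequentially weakly lower semicontinuous. It is also coercive, since \eqref{Wente} gives
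\[
\E_M(w)\ge\frac{\|w\|^4}{16\pi}-C(1+\|w\|^3).
\]
So $\E_M$ has a global minimizer $\underline w\in W_0$. Put $\underline u=h+\underline w$ and $s=D(\underline u)$. By \eqref{expand}, the Euler--Lagrange equation is the Kirchhoff-type system
\[
M'(s)\,\Delta\underline u=2\,\underline u_x\wedge\underline u_y.
\]
Thus $\underline u$ is a weak solution of $(\mathscr P_{H'})$ with $H'=1/M'(s)$.

Suppose that $s>2\pi$. Then $H'=2\pi/s$, and Theorem \ref{main}/(ii) yields
\[
D(u_0)\ge D(h)\ge s-\frac{(H's)^2}{4\pi}=s-\pi>\pi,
\]
contrary to the assumption. Therefore $s\le2\pi$ and $H'=1$, so $\underline u$ solves $(\mathscr P_1)$. Inequality \eqref{key} says exactly that no solution has energy in the interval $(D_-,D_+)$. Since $D_-+D_+=4\pi$ and $s\le2\pi$, we get $s\le D_-$.

\emph{Uniqueness.} Let $u_1\neq u_2$ be weak solutions with $D(u_j)\le2\pi$, and put $\varphi=u_1-u_2$. As in \cite{BC}, we test both equations \eqref{weak} with $\varphi$ and subtract. This gives
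\[
Q_{u_1}(\varphi)+Q_{u_2}(\varphi)=0.
\]
Both forms are non-negative by Theorem \ref{main}/(iii), so $\varphi$ lies in the kernel of each:
\[
\int_B\nabla\varphi\cdot\nabla\chi+4T(\chi,\varphi,u_j)=0\qquad\mbox{for all }\chi\in W_0,\ j=1,2.
\]
By subtraction, $T(\chi,\varphi,\varphi)=0$ for all $\chi\in W_0$. The midpoint $v=(u_1+u_2)/2$ satisfies
\[
T(\chi,v,v)=\tfrac12T(\chi,u_1,u_1)+\tfrac12T(\chi,u_2,u_2)-\tfrac14T(\chi,\varphi,\varphi),
\]
so it is also a weak solution. By the strict convexity of $D$ on $h+W_0$, we have $D(v)<2\pi$. However, $Q_v(\varphi)=\frac12\big(Q_{u_1}(\varphi)+Q_{u_2}(\varphi)\big)=0$, which contradicts Theorem \ref{main}/(iii).

(ii) We recall the argument of Heinz \cite{He2}. Let $u_0=(Rx,Ry,0)$ with $\pi R^2=c$, so that $R>1$. A weak solution $u$ would be smooth on $\overline B$. Integrating \eqref{Hsys} gives
\[
\int_{\partial B}u_r=\int_{\partial B}u\wedge u_\theta=(0,0,2\pi R^2).
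\]
Multiplying \eqref{Hsys} by $xu_x+yu_y$ and integrating gives
\[
\int_{\partial B}|u_r|^2=\int_{\partial B}|u_\theta|^2=2\pi R^2.
\]
By the Cauchy--Schwarz inequality, $2\pi R^2\le2\pi R$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{second}}]
A weak solution $u\ne\underline u$ has $D(u)>2\pi$ by Theorem \ref{exist}/(i). Since $D(u)\notin(D_-,D_+)$, it follows that $D(u)\ge D_+$.

If $D(h)<\pi$, then $D(\underline u)\le D_-<2\pi$. Near $\underline w$, the functional $\E_M$ therefore coincides with the usual energy $D(h+w)+2V(w)$, so $\underline u$ is a local minimizer of the latter. We now apply a theorem of Struwe \cite{S1}, see also \cite[Section III.5]{S3}: \emph{if $H\neq0$, the datum belongs to $W\cap L^\infty$ and has non-constant trace, and the energy has a local minimizer in the Dirichlet class, then $(\mathscr P_H)$ has a second weak solution.} The datum $h$ satisfies these assumptions, which completes the proof.
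\end{proof}

\begin{remark}
By conformal invariance, the results carry over to every smooth bounded simply connected plane domain. The proof of Theorem \ref{main}/(ii) does not depend on the size of the matrices. It shows that a Hermitian matrix function $U$ of any size, smooth near $\overline B$ and solving $U_{z\zb}=[U_{\zb},U_z]$, satisfies
\[
\frac1\pi\int_B|(U-U_0)_{\zb}|^2\le\left(\frac1\pi\int_B|U_{\zb}|^2\right)^2,
\]
where $U_0$ is the harmonic extension of $U|_{\partial B}$.
\end{remark}

\begin{remark}
Two hypotheses are essential to the method. First, $H$ must be constant for \eqref{loop} to hold, whereas Steffen's theorem also covers bounded continuous functions $H$. Second, the boundary values must be prescribed pointwise, since \eqref{key} compares $u$ with the harmonic extension of its own trace. We make no claim about variable $H$, or about the Plateau problem, in which the boundary parametrization is free.
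\end{remark}

\begin{thebibliography}{99}

\bibitem{Ba} {\sc C. Bandle}, {\it Isoperimetric inequalities and applications}. Pitman, Boston, 1980.

\bibitem{BdC} {\sc J.L. Barbosa, M. do Carmo}, {\it Stability of minimal surfaces and eigenvalues of the Laplacian}. Math. Z. {\bf 173} (1980) 13--28.

\bibitem{BDS} {\sc V. B\"ogelein, F. Duzaar, C. Scheven}, {\it Weak solutions to the heat flow for surfaces of prescribed mean curvature}. Trans. Amer. Math. Soc. {\bf 365} (2013) 4633--4677.

\bibitem{Bo} {\sc T. Boggio}, {\it Sulle funzioni di Green d'ordine $m$}. Rend. Circ. Mat. Palermo {\bf 20} (1905) 97--135.

\bibitem{BC} {\sc H. Brezis, J.-M. Coron}, {\it Multiple solutions of $H$-systems and Rellich's conjecture}. Comm. Pure Appl. Math. {\bf 37} (1984) 149--187.

\bibitem{CLZ} {\sc D.R. Cheng, L. Lin, X. Zhou}, {\it Energy convexity and uniformity of the $H$-surface flow in $\R^3$ with Dirichlet boundary condition}. arXiv:2609.30740.

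\bibitem{Do} {\sc S.K. Donaldson}, {\it Boundary value problems for Yang--Mills fields}. J. Geom. Phys. {\bf 8} (1992) 89--122.

\bibitem{DKSS} {\sc P. Duren, D. Khavinson, H.S. Shapiro, C. Sundberg}, {\it Invariant subspaces in Bergman spaces and the biharmonic equation}. Michigan Math. J. {\bf 41} (1994) 247--259.

\bibitem{DS} {\sc F. Duzaar, K. Steffen}, {\it Parametric surfaces of least $H$-energy in a Riemannian manifold}. Math. Ann. {\bf 314} (1999) 197--244.

\bibitem{Es} {\sc J.M. Espinar}, {\it The spherical cap conjecture for immersed disks}. arXiv:2609.24766.

\bibitem{FFK} {\sc F. Faraci, C. Farkas, A. Krist\'aly}, {\it Energy properties of critical Kirchhoff problems with applications}. arXiv:1810.07537.

\bibitem{Fr} {\sc D.S. Freed}, {\it The geometry of loop groups}. J. Differential Geom. {\bf 28} (1988) 223--276.

\bibitem{Ge} {\sc Y. Ge}, {\it Estimations of the best constant involving the $L^2$ norm in Wente's inequality and compact $H$-surfaces in Euclidean space}. ESAIM Control Optim. Calc. Var. {\bf 3} (1998) 263--300.

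\bibitem{GHHLW} {\sc Q. Guo, X. Huang, Y.C. Huang, F. Lin, J. Wei}, {\it On Brezis Open Problem 3.1}. arXiv:2606.08648.

\bibitem{He1} {\sc E. Heinz}, {\it \"Uber die Existenz einer Fl\"ache konstanter mittlerer Kr\"ummung bei vorgegebener Berandung}. Math. Ann. {\bf 127} (1954) 258--287.

\bibitem{He2} {\sc E. Heinz}, {\it On the nonexistence of a surface of constant mean curvature with finite area and prescribed rectifiable boundary}. Arch. Rational Mech. Anal. {\bf 35} (1969) 249--252.

\bibitem{Hi} {\sc S. Hildebrandt}, {\it On the Plateau problem for surfaces of constant mean curvature}. Comm. Pure Appl. Math. {\bf 23} (1970) 97--114.

\bibitem{LM} {\sc R. L\'opez, S. Montiel}, {\it Constant mean curvature discs with bounded area}. Proc. Amer. Math. Soc. {\bf 123} (1995) 1555--1558.

\bibitem{MN} {\sc D. Maximo, I. Nunes}, {\it Constant mean curvature disks with circular boundary}. arXiv:2609.28929.

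\bibitem{Po} {\sc K. Pohlmeyer}, {\it Integrable Hamiltonian systems and interactions through quadratic constraints}. Comm. Math. Phys. {\bf 46} (1976) 207--221.

\bibitem{PSz} {\sc G. P\'olya, G. Szeg\H{o}}, {\it Isoperimetric inequalities in mathematical physics}. Princeton University Press, 1951.

\bibitem{PSe} {\sc A. Pressley, G. Segal}, {\it Loop groups}. Oxford University Press, 1986.

\bibitem{Qu} {\sc D. Quillen}, {\it Determinants of Cauchy--Riemann operators over a Riemann surface}. Funct. Anal. Appl. {\bf 19} (1985) 31--34.

\bibitem{Ru} {\sc H. Ruchert}, {\it Ein Eindeutigkeitssatz f\"ur Fl\"achen konstanter mittlerer Kr\"ummung}. Arch. Math. {\bf 33} (1979) 91--104.

\bibitem{St1} {\sc K. Steffen}, {\it Isoperimetric inequalities and the problem of Plateau}. Math. Ann. {\bf 222} (1976) 97--144.

\bibitem{St2} {\sc K. Steffen}, {\it On the existence of surfaces with prescribed mean curvature and boundary}. Math. Z. {\bf 146} (1976) 113--135.

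\bibitem{S1} {\sc M. Struwe}, {\it Large $H$-surfaces via the mountain-pass-lemma}. Math. Ann. {\bf 270} (1985) 441--459.

\bibitem{S2} {\sc M. Struwe}, {\it Plateau's problem and the calculus of variations}. Mathematical Notes 35, Princeton University Press, 1988.

\bibitem{S3} {\sc M. Struwe}, {\it Variational methods}. Fourth edition, Springer, Berlin, 2008.

\bibitem{Uh} {\sc K. Uhlenbeck}, {\it Harmonic maps into Lie groups (classical solutions of the chiral model)}. J. Differential Geom. {\bf 30} (1989) 1--50.

\bibitem{We} {\sc H.C. Wente}, {\it An existence theorem for surfaces of constant mean curvature}. J. Math. Anal. Appl. {\bf 26} (1969) 318--344.

\end{thebibliography}
\end{document}
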